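\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\dly}{\dim_{\mathrm{Ly}}}
\theoremstyle{definition}\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{CP-chains and dimension preservation for projections of ergodic measures on planar repellers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Product, Bernoulli and Gibbs measures invariant under $(\times m,\times n)$, with $m,n$ multiplicatively independent, are known to have the expected dimension under every non-principal projection. B\'ar\'any, Hochman and Rapaport proved an analogous result for Bernoulli measures on irreducible self-affine sets. We consider instead an arbitrary ergodic measure $\mu$, with distinct Lyapunov exponents, on an arbitrary $C^{1+\alpha}$ planar repeller. We prove that either $\mu$ has an invariant line field transverse to its weak Oseledets direction, or its dimension equals its Lyapunov dimension and every $C^1$ projection that does not collapse the weak direction has dimension $\min\{1,\dim\mu\}$. This gives a dichotomy for the dimension of dominated repellers, and extends the Ren--Shen dichotomy for Weierstrass-type functions from the analytic to the $C^{1+\alpha}$ class. On conformal repellers we show that a projection can lose dimension only if some iterate preserves its direction on a set of positive measure, which answers a question of Jordan and Rapaport in the plane. The proof combines Wu's theorem on projections of CP-chains with a count of the orbits that start near a fibre of the projection.
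\end{abstract}

\section{Introduction}
Magnifying a measure around a typical point turns questions about its geometry into questions about a stationary process. Hochman and Shmerkin \cite{HS} used these processes, Furstenberg's \emph{CP-chains} \cite{Fu}, to show that for certain dynamically defined measures Marstrand's projection theorem has no exceptions other than the evident ones. They treated products of a $\times m$-invariant and a $\times n$-invariant measure. Ferguson, Fraser and Sahlsten \cite{FFS} passed to Bernoulli measures for the toral map $T_{m,n}(x,y)=(mx,ny)$, and Almarza to Gibbs measures.

\begin{theorem}[\cite{Al}]\label{almarza}
Let $\log m/\log n$ be irrational and let $\mu$ be a $T_{m,n}$-invariant measure that is the push-forward of a Gibbs measure for a H\"older potential. Then $\dim\pi\mu=\min\{1,\dim\mu\}$ for every orthogonal projection $\pi$ other than the two coordinate projections.
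\end{theorem}

One would like to know how much of this phenomenon depends on the linearity of the map and on the short memory of the measure. B\'ar\'any, Hochman and Rapaport \cite{BHR} computed the dimension of Bernoulli measures, and of all their projections, on separated planar self-affine sets with strongly irreducible and proximal linear parts; see also \cite{FK,HR,BKK}. Bruce and Jin \cite{BJ} treated projections of Gibbs measures on self-conformal sets. Jordan and Rapaport \cite{JR} handled all ergodic measures on homogeneous self-similar sets with an irrational rotation, and left the self-conformal case open. For maps that are both nonlinear and non-conformal, even the dimension of the measure is hard to find. Feng and Simon proved a general upper bound \cite{FS1}, and equality for almost every parameter in certain families \cite{FS2}. Ren and Shen \cite{RS} settled the case of analytic Weierstrass-type graphs.

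In this paper we allow both an arbitrary smooth map and an arbitrary ergodic measure. Let $f$ be a $C^{1+\alpha}$ map from an open subset $U$ of $\RR^2$, $\RR\times\TT$ or $\TT^2$ to the same surface. A compact set $\Lambda\subset U$ is a \emph{repeller} if
$$f(\Lambda)=\Lambda=\{x: f^nx\in U\text{ for all }n\ge0\}$$
and $\|(Df^n_x)^{-1}\|\le C\rho^n$ on $\Lambda$ for some $C$ and $\rho<1$. Examples are the torus under an expanding map and strongly separated self-affine sets. An ergodic measure $\mu$ on $\Lambda$ has entropy $h$, Lyapunov exponents $0<\chi_1\le\chi_2$, and \emph{Lyapunov dimension}
$$\dly\mu=\min\Big\{\frac h{\chi_1},\ 1+\frac{h-\chi_1}{\chi_2}\Big\}.$$
If $\chi_1<\chi_2$, the vectors that grow at rate $\chi_1$ form an invariant line field $E^w$, the \emph{weak direction}. We call $\mu$ \emph{reducible} if there is a measurable line field $E$ with $Df_xE(x)=E(fx)$ and $E(x)\ne E^w(x)$ for $\mu$-a.e.\ $x$, and \emph{irreducible} otherwise.

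\begin{theorem}\label{main}
Let $\mu$ be an irreducible ergodic measure with $\chi_1<\chi_2$ on a $C^{1+\alpha}$ repeller $\Lambda$.
\begin{enumerate}
\item $\mu$ is exact dimensional and $\dim\mu=\dly\mu$.
\item Let $\pi$ be any real $C^1$ function defined near $\Lambda$, and let $Z$ be the set of $x$ such that $d\pi_x$ does not vanish on $E^w(x)$. If $\mu(Z)>0$, then $\pi(\mu|_Z)$ is exact dimensional and
$$\dim\pi(\mu|_Z)=\min\{1,\dim\mu\}.$$
\end{enumerate}
\end{theorem}

Part 2 is local, so it applies to orthogonal projections of $\TT^2=[0,1)^2$. No separation or Diophantine condition is placed on the derivatives. To our knowledge the theorem is new for general ergodic measures even on self-affine sets. Irreducibility cannot be dropped: part 1 fails for Bernoulli measures on many Bedford--McMullen carpets, and part 2 fails for $T_{2,4}$. Every $T_{m,n}$-invariant measure with $m<n$ is reducible, so Theorem \ref{main} does not contain Theorem \ref{almarza}. It shows that arithmetic hypotheses such as the one in Theorem \ref{almarza} can only be needed when there is an invariant splitting.

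Call $\Lambda$ \emph{dominated} if over the space of backward orbits $\hat x=(x_0,x_{-1},\dots)$ there is a continuous invariant splitting $E^w(x_0)\oplus E^s(\hat x)$ in which the \emph{strong direction} $E^s$ is expanded uniformly exponentially faster than $E^w$. Call it \emph{special} if $E^s(\hat x)$ depends only on $x_0$.

\begin{corollary}\label{dominated}
Let $\Lambda$ be a transitive, dominated $C^{1+\alpha}$ repeller that is not special, and let $s=\sup_\mu\dly\mu$.
\begin{enumerate}
\item Theorem \ref{main} applies to the Gibbs measure of every H\"older potential.
\item $\dim_H\Lambda=\dim_B\Lambda=s$, and $\dim_H\pi(\Lambda)=\min\{1,s\}$ for every $C^1$ function $\pi$ such that $d\pi_x$ does not vanish on $E^w(x)$ for some $x\in\Lambda$.
\item If distinct backward orbits of a point always have distinct strong directions, then the conclusions of Theorem \ref{main} hold for every ergodic measure.
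\end{enumerate}
\end{corollary}

\begin{corollary}\label{weier}
Let $n\ge2$ be an integer, $1<a<n$ and $\psi\in C^{1+\alpha}(\TT)$. Suppose that $W(y)=\sum_{k\ge0}a^{-k-1}\psi(n^ky)$ is not $C^1$.
\begin{enumerate}
\item The graph of $W$ has Hausdorff dimension $2-\log a/\log n$.
\item If $a=m$ is an integer, then every Gibbs measure $\mu$ for the toral map $(x,y)\mapsto(mx-\psi(y),ny)$ satisfies $\dim\mu=\dly\mu$, and $\dim\pi\mu=\min\{1,\dim\mu\}$ for every orthogonal projection $\pi$ except the one onto the $y$-axis.
\end{enumerate}
\end{corollary}

Part 1 was proved for analytic $\psi$ in \cite{RS}. The hypothesis holds for every nonzero multiple of the sine function, so part 2 applies to arbitrarily small perturbations of $T_{m,n}$, whether or not $m$ and $n$ are independent.

The same proof treats \emph{conformal} repellers, those for which $Df_x$ is a similarity for every $x\in\Lambda$.

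\begin{theorem}\label{conformal}
Let $\mu$ be an ergodic measure on a conformal $C^{1+\alpha}$ repeller and let $\pi$ be a $C^1$ function with $d\pi\neq0$ $\mu$-a.e. Suppose that
\begin{equation}\label{noninv}
\mu\{x: Df^n_x(\ker d\pi_x)=\ker d\pi_{f^nx}\}=0\quad\text{for all }n\ge1.
\end{equation}
Then $\pi\mu$ is exact dimensional and $\dim\pi\mu=\min\{1,\dim\mu\}$.
\end{theorem}

\begin{corollary}\label{julia}
Let $\mu$ be an ergodic measure on a repeller $\Lambda\subset\mathbb C$ of a rational map of degree at least two, and let $\pi$ be an orthogonal projection. If $\mu$ gives no mass to any fibre of $\pi$, then $\dim\pi\mu=\min\{1,\dim\mu\}$.
\end{corollary}

The proofs in \cite{FFS,Al} show that $\mu$ generates a CP-chain, which requires the pointwise convergence of averages taken at two different speeds. We only use a subsequential limit of the magnifications of $\mu$, averaged over all points. The main external input is Wu's theorem \cite{Wu} that an ergodic CP-chain has only countably many exceptional directions; Orponen \cite{Or} proved a related result for Ahlfors regular sets. Irreducibility makes the strong direction non-atomic given the point, so it avoids these exceptions. This gives information at one very small scale and on average. We turn it into pointwise information at all scales by a counting argument.

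Several ideas have precedents. Ledrappier \cite{Le} and Rapaport \cite{Ra} applied projection theorems to the distribution of the strong direction, when that distribution has large dimension. Falconer and Kempton \cite{FK} bounded an arbitrary projection from below by the projection along the strong direction. Austin's proof \cite{Au} of the Shmerkin--Wu theorem suggested applying the projection theorem to the measure that is not conditioned on the direction. The counting argument is a relative of the local entropy averages of \cite{HS}.

The paper is organized as follows. Section \ref{seccp} recalls CP-chains and derives an estimate for the mass of strips. Section \ref{secsmooth} sets up the smooth dynamics and states the technical form of the main result. Section \ref{secergodic} contains two ergodic lemmas. Section \ref{secfields} studies invariant line fields and deduces the statements above from the technical result, which is proved in Section \ref{secproof}.

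\section{Magnification dynamics and dimension}\label{seccp}
\subsection{Preliminaries}
All logarithms, entropies and exponents are in base 2. We write $\dim_*\nu$ for the infimum of the Hausdorff dimensions of sets of positive measure. It equals the essential infimum of the lower local dimension. A measure is \emph{exact dimensional} if its local dimension exists and is constant almost everywhere. We will use the following upper bound.

\begin{theorem}[Feng and Simon \cite{FS1}]\label{upper}
On a $C^1$ repeller $\Lambda$, the upper local dimension of an ergodic measure $\mu$ is at most $\dly\mu$ almost everywhere. The upper box dimension of $\Lambda$ is at most the zero of the singular value pressure, which by the variational principle is $\sup_\mu\dly\mu$.
\end{theorem}

Let $\cD_j$ be the partition into dyadic squares of side $2^{-j}$, and let $\cD_j(y)$ be the square containing $y$. For such a square $D$, let $\mu^D$ be the normalized restriction of $\mu$ to $D$, rescaled to $[0,1]^2$. Let $\Xi$ be the compact space of pairs $(\eta,z)$, where $\eta$ is a probability measure on $[0,1]^2$ and $z\in[0,1]^2$. The magnification map is $S(\eta,z)=(\eta^{\cD_1(z)},2z\bmod1)$.

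\begin{definition}
A \emph{CP-chain} is an $S$-invariant distribution $Q$ on $\Xi$ under which the conditional law of $z$ given $\eta$ is $\eta$.
\end{definition}

The ergodic components of a CP-chain are CP-chains. If $Q$ is ergodic, then $Q$-a.e.\ $\eta$ is exact dimensional, and $Q$-a.e.
\begin{equation}\label{cpdim}
\lim_{M\to\infty}-\frac1M\log\eta(\cD_M(z))=\dim\eta=\dim Q:=\int H(\eta,\cD_1)\,dQ .
\end{equation}
See \cite{Fu,HS}. Let $\PP$ be the space of lines through the origin, and let $\pi_\theta$ be the orthogonal projection with kernel $\theta\in\PP$.

\begin{theorem}[{Wu \cite[Theorem 1.5]{Wu}}]\label{wu}
Let $Q$ be an ergodic CP-chain in the plane. For all but countably many $\theta\in\PP$, we have $\dim_*\pi_\theta\eta=\min\{1,\dim Q\}$ for $Q$-a.e.\ $\eta$.
\end{theorem}

The theorem is stated in \cite{Wu} for the $Q$-average of the dimension. This is equivalent, since the inequality $\le$ always holds.

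\subsection{A CP-chain associated with $\mu$}
From now on $\mu$ is an ergodic measure on a repeller $\Lambda$. By Fubini's theorem we may translate the coordinates so that $(2^jy\bmod1)_{j\ge0}$ is equidistributed for $\mu$-a.e.\ $y$. In particular $\mu$ gives no mass to the dyadic grid lines.

Let $\bQ_N$ be the law of $(y,\mu^{\cD_j(y)},2^jy\bmod1)\in\Lambda\times\Xi$, where $y$ has law $\mu$ and $j$ is independent and uniform in $\{0,\dots,N-1\}$. Fix a sequence $\mathcal N$ along which $\bQ_N$ converges weakly to some $\bQ=\int\delta_y\times Q_y\,d\mu(y)$.

A continuous function of $y$ is nearly constant on small squares. Hence, under $\bQ$, the conditional law of $z$ given $(y,\eta)$ is $\eta$. Since $z$ is uniformly distributed, almost every $\eta$ gives no mass to the grid lines. It follows that $S$, $\eta(\cD_M(z))$ and $H(\eta,\cD_1)$ are continuous at $\bQ$-a.e.\ point. So $\bQ$ is invariant under $\mathrm{id}\times S$, and $Q_y$ is a CP-chain for a.e.\ $y$. By \eqref{cpdim}, the chain rule and Fatou's lemma,
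\begin{equation}\label{meandim}
\int\dim\eta\,d\bQ=\lim_{N\in\mathcal N}\frac1NH(\mu,\cD_N)\ge\dim_*\mu .
\end{equation}
The quantity that governs the rest of the paper is
$$\beta=\int\min\{1,\dim\eta\}\,d\bQ .$$

\subsection{The mass of strips}
A measure $\Theta=\int\delta_y\times\nu_y\,d\mu(y)$ on $\Lambda\times\PP$ is \emph{diffuse} if $\nu_y$ has no atoms for a.e.\ $y$. Define the strip
$$\Sigma_{j,L}(y,\theta)=\{y'\in\cD_j(y):\operatorname{dist}(y'-y,\theta)\le10\cdot2^{-j-L}\}.$$

\begin{proposition}\label{strips}
Let $\Theta$ be diffuse and $\epsilon>0$. For every large $L$ there are arbitrarily large $j$ for which the following holds. There is a function $b:\Lambda\to\{0,\dots,L\}$, constant on the squares of $\cD_{j+L}$, such that $\int b\,d\mu\ge(\beta-\epsilon)L$ and such that the set
$$B=\{(y,\theta): b(y)\ge1,\ \mu(\Sigma_{j,L}(y,\theta))\ge2^{-b(y)}\mu(\cD_j(y))\}$$
satisfies $\Theta(B)\le\epsilon$.
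\end{proposition}

\begin{proof}
Adjoin to $\bQ_N$ and $\bQ$ a coordinate $\theta$ with conditional law $\nu_y$. The extended measures still converge along $\mathcal N$. Indeed, the marginal of $y$ is always $\mu$, so bounded measurable functions of $y$ may be approximated in $L^1(\mu)$ by continuous ones.

Let $\Sigma$ be the closed strip of half-width $10\cdot2^{-L}$ through $z$ in direction $\theta$, and put $\tilde b=\min\{L,-\log\eta(\cD_L(z))\}$. Apply Theorem \ref{wu} to the ergodic components of $Q_y$. Since $\nu_y$ gives no mass to countable sets, Fubini's theorem and \eqref{cpdim} show that, almost surely for the limit measure,
$$\liminf_{L\to\infty}-\frac1L\log\eta(\Sigma)\ \ge\ \min\{1,\dim\eta\}=\lim_{L\to\infty}\frac{\tilde b}L .$$
Let $\tau=\epsilon/10$. For large $L$, the mean of $\tilde b$ therefore exceeds $(\beta-\tau)L$, and the event $\eta(\Sigma)\ge2^{\tau L-\tilde b}$ has probability less than $\tau^2$. The function $\eta(\Sigma)$ is upper semicontinuous in $(\eta,z,\theta)$, and $\tilde b$ is continuous almost everywhere. So both statements also hold for $\bQ_N$ when $N\in\mathcal N$ is large.

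Discard the indices $j<\tau N$, and those for which the conditional probability of the event exceeds $\tau$. This removes a proportion at most $2\tau+1/N$ of the indices. For some remaining $j$, the conditional mean of $\tilde b$ is at least $(\beta-4\tau)L$. Take this $j$ and $b=\max\{0,\lfloor\tilde b-\tau L\rfloor\}$.
\end{proof}

\section{The smooth dynamical setting}\label{secsmooth}
\subsection{Inverse branches and coding}
The following facts about expanding maps are standard, after increasing $C$ and $\rho<1$ if necessary. There is $r_0>0$ such that, for $x\in\Lambda$ and $n\ge0$, the map $f^n$ has an inverse branch $\varphi_{x,n}$ on $B(f^nx,r_0)$ that sends $f^nx$ to $x$ and satisfies $\|D\varphi_{x,n}\|\le C\rho^n$. If $|f^ix-f^ix'|<r_0$ for $0\le i\le n$, then $x'=\varphi_{x,n}(f^nx')$.

Fix a dyadic partition $\cP=\cD_{j_*}$ into squares of diameter less than $r_0$, and write $\cP_k^n=\bigvee_{i=k}^nf^{-i}\cP$. Partitions are restricted to $\Lambda$, so they are finite. The atoms of $\cP_0^n$ shrink to points, so $\cP$ is a one-sided generator. Put
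$$A_n(x)=(Df^n_x)^{-1},\qquad\text{so that}\qquad A_{n+k}(x)=A_n(x)A_k(f^nx).$$
Almost surely $\frac1n\log\|A_n(x)\|\to-\chi_1$. The ratios $\|A_{n+1}\|/\|A_n\|$ are bounded above and below.

Let $(\hat\Lambda,\hat f,\hat\mu)$ be the natural extension, that is, the space of backward orbits. If $\chi_1<\chi_2$, Oseledets' theorem gives an invariant splitting $E^w(x_0)\oplus E^s(\hat x)$ for $\hat\mu$-a.e.\ $\hat x$.

\subsection{Bounding distortion}
Let $\gamma=\frac\alpha2\log(1/\rho)$ and
$$\kappa_n(x)=\sup_{k\ge0}\frac{\|A_n(x)\|\,\|A_k(f^nx)\|}{\|A_{n+k}(x)\|}.$$
We say that $n$ is an \emph{$R$-regular time} for $x$ if $\kappa_i(x)\le R\,2^{\gamma(n-i)}$ for $0\le i\le n$.

\begin{lemma}\label{regular}
Suppose that $\chi_1<\chi_2$ or that $\Lambda$ is conformal.
\begin{enumerate}
\item For every $\epsilon>0$ there is $R$ such that, for all $x$ outside a set of measure $\epsilon$, the times that are not $R$-regular have upper density at most $\epsilon$.
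\item Suppose $\chi_1<\chi_2$. For a.e.\ $\hat x$ and every covector $v$ that does not vanish on $E^w(x_0)$, we have $\inf_n\|vA_n(x_0)\|/\|A_n(x_0)\|>0$, and the angle between $Df^n_{x_0}(\ker v)$ and $E^s(\hat f^n\hat x)$ tends to zero.
\end{enumerate}
\end{lemma}

\begin{proof}
In the conformal case $\kappa_n=1$. Suppose $\chi_1<\chi_2$, and let $v^s,v^w$ be unit covectors vanishing on $E^s(\hat x)$ and $E^w(x_0)$ respectively. Then $a_n(\hat x)=\|v^sA_n(x_0)\|$ is a multiplicative cocycle. Oseledets' theorem gives $a_n=2^{-n\chi_1+o(n)}$ and $\|v^wA_n\|=2^{-n\chi_2+o(n)}$. Every covector is a combination of $v^s$ and $v^w$, and $Df^n(\ker v)=\ker(vA_n)$. This proves part 2, and shows that
$$1\le\Gamma(\hat x):=\sup_n\|A_n(x_0)\|/a_n(\hat x)<\infty .$$
From $a_n\le\|A_n\|\le\Gamma a_n$ we get $\kappa_n(x_0)\le\Gamma(\hat x)\Gamma(\hat f^n\hat x)$.

The function $\log\Gamma\circ\hat f-\log\Gamma$ is bounded. By the ergodic theorem and recurrence, $\log\Gamma(\hat f^{-k}\hat x)=o(k)$ almost surely. So $\Gamma^*(\hat x)=\sup_{k\ge0}2^{-\gamma k}\Gamma(\hat f^{-k}\hat x)$ is finite. The time $n$ is $R$-regular whenever $\Gamma(\hat x)\Gamma^*(\hat f^n\hat x)\le R$, and part 1 follows from the ergodic theorem.
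\end{proof}

\begin{lemma}\label{distortion}
For all $R,\omega>0$ there is $\delta>0$ such that, if $n$ is $R$-regular for $x$ and $|y-f^nx|\le\delta$, then $\|D\varphi_{x,n}(y)-A_n(x)\|\le\omega\|A_n(x)\|$.
\end{lemma}

\begin{proof}
Let $x'=\varphi_{x,n}(y)$. Since $|f^ix-f^ix'|\le C\rho^{n-i}\delta$, the matrices $E_i=A_1(f^ix')-A_1(f^ix)$ satisfy $\|E_i\|\le C_1\delta^\alpha2^{-2\gamma(n-i)}$. For $k\le n$ we have the telescoping identity
$$A_k(x')-A_k(x)=\sum_{i<k}A_i(x')\,E_i\,A_{k-i-1}(f^{i+1}x).$$
Assume inductively that $\|A_i(x')\|\le2\|A_i(x)\|$ for $i<k$. Then $\|A_i(x')\|\le C_2\|A_{i+1}(x)\|$, and the sum has norm at most
$$C_1C_2\,\delta^\alpha\sum_{i<k}2^{-2\gamma(n-i)}\kappa_{i+1}(x)\,\|A_k(x)\|\le C_3R\,\delta^\alpha\|A_k(x)\| .$$
The constants depend only on $f$. For small $\delta$ the induction continues, and $k=n$ gives the claim.
\end{proof}

\subsection{Admissible projections}
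For a $C^1$ function $\pi$ with $d\pi_x\ne0$, write $\theta_n(x)=Df^n_x(\ker d\pi_x)$.

\begin{definition}
Let $\pi$ be $C^1$ near $\Lambda$ and let $\mu(Z)>0$. The pair $(\pi,Z)$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] $\inf_n\|d\pi_xA_n(x)\|/\|A_n(x)\|>0$ for a.e.\ $x\in Z$.
\item[(A2)] For a.e.\ $x\in Z$ the measures $\frac1N\sum_{n<N}\delta_{(f^nx,\theta_n(x))}$ converge weakly to a measure $\Theta_x$ with first marginal $\mu$, and $\Theta=\mu(Z)^{-1}\int_Z\Theta_x\,d\mu(x)$ is diffuse.
\end{enumerate}
\end{definition}

All the results in the introduction will follow from the next theorem.

\begin{theorem}\label{technical}
Suppose that $\chi_1<\chi_2$ or that $\Lambda$ is conformal, and that there is an admissible pair $(\pi_0,Z_0)$ with $\mu(Z_0)=1$. Then $\mu$ is exact dimensional of dimension $\dly\mu$. For every admissible pair $(\pi,Z)$, the measure $\pi(\mu|_Z)$ is exact dimensional of dimension $\min\{1,\dly\mu\}$.
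\end{theorem}

\section{Ergodic lemmas}\label{secergodic}
The first lemma compares balls with cylinders.

\begin{lemma}\label{balls}
For every $\epsilon>0$, a.e.\ $x$ and all large $n$, the ball $B(x,2^{-(\chi_2+\epsilon)n})$ meets at most $2^{\epsilon n}$ atoms of $\cP_0^n$.
\end{lemma}

\begin{proof}
Choose $q$ such that $u=\frac1q\log\|Df^q\|$ has $\int u\,d\mu<\chi_2+\epsilon/4$. Choose a small $r$ such that $u$ varies by less than $\epsilon/4$ on $r$-balls centred in $\Lambda$, and the $r$-neighbourhood of the grid lines of $\cP$ has measure less than $\epsilon/3$. Averaging over the $q$ ways of cutting an orbit into blocks of length $q$ gives
$$\log\|Df^i_{x'}\|\le\sum_{k<i}u(f^kx')+C_q .$$
So, for a.e.\ $x$, if the orbit of $x'$ stays $r$-close to that of $x$ before time $i$, then $\|Df^i_{x'}\|\le C(x)2^{(\chi_2+\epsilon/2)i}$. By induction on $i$ and the mean value theorem, for large $n$ the whole ball stays $r$-close to the orbit of $x$ up to time $n$.

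Points of the ball thus have the same $\cP$-symbol as $x$, except when $f^ix$ is $r$-close to a grid line. For large $n$ there are at most $\epsilon n/2$ such times, and at each of them there are at most four possible symbols.
\end{proof}

The second says that the past cannot confine the future to few itineraries.

\begin{lemma}\label{fano}
Let $\delta,\epsilon>0$ and let $K$ be large enough. Let $n\ge0$, and let $E$ be a Borel set such that, for every $P\in\cP_0^n$, the set $E\cap P$ meets at most $2^{(h-\delta)K}$ atoms of $\cP_0^{n+K}$. Then $\mu(E)\le\epsilon$.
\end{lemma}

\begin{proof}
Let $\mathcal W=\cP_{n+1}^{n+K}$. Conditioning on $\{E,E^c\}$, and using Gibbs' inequality on $E^c$, we get
$$Kh\le H(\mathcal W\mid\cP_0^n)\le1+\mu(E)(h-\delta)K+\int_{E^c}-\log\mu(\mathcal W(x))\,d\mu(x).$$
By the $L^1$ Shannon--McMillan--Breiman theorem and invariance, the integral is $\mu(E^c)hK+o(K)$, uniformly in $n$ and $E$. Hence $\delta K\mu(E)\le o(K)$.
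\end{proof}

\section{Invariant line fields}\label{secfields}
In this section we deduce the results of the introduction from Theorem \ref{technical}. Let $F(x,\theta)=(fx,Df_x\theta)$.

\begin{lemma}\label{atoms}
Let $\Theta=\int\delta_y\times\nu_y\,d\mu(y)$ be $F$-invariant and not diffuse. Then for a.e.\ $x$ the set $\cF(x)$ of atoms of $\nu_x$ of maximal mass is finite and nonempty, and $Df_x\cF(x)=\cF(fx)$.
\end{lemma}

\begin{proof}
Let $\mu_y$ be the conditional measure of $\mu$ on $f^{-1}(y)$. Invariance says that $\nu_y=\int Df_x\nu_x\,d\mu_y(x)$. So the maximal mass $w(y)$ of an atom of $\nu_y$ satisfies $w(y)\le\int w\,d\mu_y$. Both sides have the same integral, so they are equal. Thus $w\circ f$ is a conditional expectation of $w$ with the same $L^2$ norm, and $w\circ f=w$. By ergodicity $w$ is a positive constant.

The invariance relation now forces $\cF(fx)\subset Df_x\cF(x)$ almost surely. The cardinalities of these sets are bounded and have the same integral, so the sets are equal.
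\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Theta$ be the law of $(x_0,E^s(\hat x))$. By Lemma \ref{regular} and the ergodic theorem, a pair $(\pi,Z)$ as in the statement satisfies (A1), and its empirical measures converge to $\Theta$.

Suppose $\Theta$ is not diffuse, and take $\cF$ from Lemma \ref{atoms}. Since $E^s\neq E^w$, we have $E^w(x)\notin\cF(x)$. By Lemma \ref{regular}, the diameter of $\cF(f^nx)$ tends to zero. By recurrence $\cF$ is a single line, so $\mu$ is reducible. This contradiction shows that $(\pi,Z)$ is admissible.

It remains to find one pair with $\mu(Z)=1$. Let $\sigma$ be the sine function rescaled to period 1, and consider the functions $(x,y)\mapsto\sigma(x)+t\sigma(y)$. At a point off the dyadic grid lines, the differential vanishes on $E^w$ for at most one $t$. So all but countably many $t$ give such a pair, and Theorem \ref{technical} applies.
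\end{proof}

\begin{proof}[Proof of Theorem \ref{conformal}]
We show that $(\pi,\Lambda)$ is admissible. Condition (A1) is clear. The map $F$ preserves the product of $\mu$ with Lebesgue measure, so for a.e.\ $x$ the empirical measures of the $F$-orbit of $(x,\theta)$ converge for a.e.\ $\theta$. Since $F$ is isometric on fibres, they converge for every $\theta$. This defines $\Theta_x$ and the $F$-invariant measure $\Theta$.

Suppose $\Theta$ is not diffuse, and take $\cF$ from Lemma \ref{atoms}. The function $d(y,\theta)=\operatorname{dist}(\theta,\cF(y))$ is constant along $F$-orbits over a.e.\ point. By Lusin's theorem there are compact sets $Y$, of measure arbitrarily close to 1, on which $\cF$ is continuous. The orbit of $(x,\theta_0(x))$ visits the closed set $\{y\in Y,\ d(y,\theta)=d(x,\theta_0(x))\}$ with frequency $\mu(Y)$. Hence $d=d(x,\theta_0(x))$ holds $\Theta_x$-a.e.

Since $\Theta$ gives positive mass to $\{d=0\}$, the set $V=\{x:\ker d\pi_x\in\cF(x)\}$ has positive measure. For a.e.\ $x\in V$ there are infinitely many $n$ with $f^nx\in V$, and for these $n$ the line $(Df^n_x)^{-1}\ker d\pi_{f^nx}$ lies in the finite set $\cF(x)$. Two times $n<n'$ give the same line. Then $Df^{n'-n}$ maps $\ker d\pi_{f^nx}$ to $\ker d\pi_{f^{n'}x}$, which contradicts \eqref{noninv}.
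\end{proof}

\begin{proof}[Proof of Corollary \ref{julia}]
If \eqref{noninv} holds, apply Theorem \ref{conformal}. Otherwise $\mu$ gives positive mass to $\{(f^n)'\in\RR\}$ for some $n$. As $(f^n)'$ is not constant, this set is a countable union of analytic arcs and points. Taking preimages and using ergodicity, $\mu$ is carried by countably many analytic arcs and points.

By hypothesis, $\mu$ has no atoms and gives no mass to an arc on which $\pi$ is constant. On any other arc, $\pi$ is locally bi-Lipschitz outside a countable set. The measure $\mu$ is exact dimensional of dimension $h/\chi_1$ (see \cite{PU}), so $\dim\pi\mu=\dim\mu\le1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dominated}]
Suppose $\mu$ is reducible, with line field $E$. By Lemma \ref{regular} and recurrence, $E^s(\hat x)=E(x_0)$ almost surely.

A Gibbs measure has full support, and its conditional measures on $f^{-1}(y)\cap\Lambda$ give positive mass to every point \cite{PU}. If it were reducible then, by continuity, $E^s$ would be constant on the backward orbits of a.e.\ point. These points are dense, and backward orbits can be continued to nearby points of $\Lambda$ by inverse branches. So $\Lambda$ would be special. This proves part 1.

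The field $E^w$ is H\"older continuous, as is standard for dominated splittings. Let $u_1=\log\|Df|_{E^w}\|$ and $u_2=\log|\det Df|-u_1$, whose integrals are $\chi_1$ and $\chi_2$. Choose $t$ so that the H\"older potential $-\min\{t,1\}u_1-\max\{t-1,0\}u_2$ has zero pressure. By the variational principle, its Gibbs measure has Lyapunov dimension $t$, and $t=s$. This measure has full support, so part 2 follows from part 1 and Theorem \ref{upper}.

Under the hypothesis of part 3, reducibility implies that almost every point determines its backward orbit. An invertible system with a finite one-sided generator has zero entropy. Then $\dly\mu=0$, and the conclusions follow from Theorem \ref{upper}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{weier}]
Let $f(x,y)=(ax-\psi(y),ny)$. On the cylinder, the graph $\{(W(y),y)\}$ is a transitive dominated repeller. If $a$ is an integer, so is the whole torus. In both cases $E^w$ is horizontal and $E^s$ is spanned by $(u,1)$, where
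$$u=-\frac1n\sum_{k\ge1}(a/n)^{k-1}\psi'(y_{-k}).$$
If the repeller is special, then $u$ is a continuous function of $y_0$ and $nu(ny)=au(y)-\psi'(y)$. Integrating gives $\int u=0$, so $u$ has a periodic primitive $V$. After adding a constant to $V$, we have $V(ny)=aV(y)-\psi(y)$. The only bounded solution of this equation is $W$, so $W$ would be $C^1$.

Hence Corollary \ref{dominated} applies. On the graph the exponents are $\log a$ and $\log n$ and the maximal entropy is $\log n$, so $s=2-\log a/\log n$.
\end{proof}

\section{Proof of the main result}\label{secproof}
We now prove Theorem \ref{technical}, under its standing assumption that $\chi_1<\chi_2$ or $\Lambda$ is conformal. There are four steps.
\begin{enumerate}
\item Points near a fibre of $\pi$ are constrained, at each regular time, to lie in a thin strip. By Proposition \ref{strips}, their itineraries then grow at exponential rate at most $h-\beta\chi_1$.
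\item This gives lower bounds for the dimensions of $\pi\mu$ and of $\mu$ in terms of $\beta$.
\item The number $\beta$ is only an average. Applying the same count to bounded windows of time, we show that $\dim\eta\ge\beta$ almost surely.
\item Comparing the last two steps determines $\beta$.
\end{enumerate}

\subsection{Counting itineraries near a fibre}
\begin{proposition}\label{count}
Let $(\pi,Z)$ be admissible, $\epsilon>0$ and $\lambda\ge0$. There are Borel sets $G(n,K)\subset Z$ and a number $K_0$ with the following properties.
\begin{enumerate}
\item[(i)] For $K\ge K_0$, $n\ge0$, $P\in\cP_0^n$ and any interval $J\subset\RR$, the set
$$E=\{x\in G(n,K)\cap P:\ \pi(x)\in J,\ \|A_{n+K}(x)\|\ge2^{\epsilon K}|J|\}$$
meets at most $2^{(h-\beta\chi_1+\epsilon)K}$ atoms of $\cP_0^{n+K}$.
\item[(ii)] Every $x\in Z$ outside a set of measure $\epsilon$ lies in $G(n,K)$ for all large $K$ and all $n\le\lambda K$.
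\item[(iii)] For $K\ge K_0$, we have $\limsup_N\frac1N\sum_{n<N}\mu(Z\setminus G(n,K))\le\epsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Parameters.} Let $\tau>0$ be small in terms of $\epsilon$, $\lambda$ and $\chi_1$. By (A1) and Lemma \ref{regular}, there are $R$ and $Z_1\subset Z$ with $\mu(Z\setminus Z_1)<\tau$ and the following property. For $x\in Z_1$, the times that are not $R$-regular have upper density at most $\tau$, and
\begin{equation}\label{transv}
\|d\pi_xA_i(x)\|\ge\|A_i(x)\|/R\quad\text{for all }i\ge0 .
\end{equation}
Next take a large integer $p$ and put $L=\lfloor(\chi_1-\tau)p\rfloor$. We require that Proposition \ref{strips} apply to $\Theta$ and $L$ with error $\tau^2$, that $\|A_p\|\le1/3$ on $\Lambda$, and that
$$\mu\{\|A_p\|>2^{-L}\}<\tau,\quad H(\cP_0^{p-1})+2\le(h+\tau)p,\quad\log(L+1)\le\tau p .$$
Finally take $j\ge j_*$, $b$ and $B$ from Proposition \ref{strips}, and let $\cA=\cP_0^{p-1}\vee f^{-p}\cD_j$. We choose $j$ so large that the following hold.
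\begin{enumerate}
\item[(a)] If $x\in Z_1$, the time $i$ is $R$-regular for $x$, and $v=d\pi_xA_i(x)$, then $\|d(\pi\circ\varphi_{x,i})-v\|\le2^{-L}\|v\|$ on the square $\cD_j(f^ix)$.
\item[(b)] For every $y\in\Lambda$, the atom $\cA(y)$ has diameter at most $3\|A_p(y)\|2^{-j}$.
\end{enumerate}
Property (a) follows from Lemma \ref{distortion}, \eqref{transv} and the uniform continuity of $d\pi$. Property (b) holds because $\cA(y)\subset\varphi_{y,p}(\cD_j(f^py))$ and $p$ is fixed.

Consider the conditional information
$$I(y)=-\log\frac{\mu(\cA(y)\cap\cD_j(y))}{\mu(\cD_j(y))}.$$
It takes finitely many values off a null set. By (b), an atom of $\cA$ meets at most four squares of $\cD_j$. Since $H(f^{-p}\cD_j)=H(\cD_j)$, we obtain
\begin{equation}\label{info}
\int I\,d\mu\le H(\cA)+2-H(\cD_j)\le H(\cP_0^{p-1})+2\le(h+\tau)p .
\end{equation}

\emph{Good times.} Call a time $i$ \emph{good} for $x$ if it is $R$-regular, $\|A_p(f^ix)\|\le2^{-L}$, and $(f^ix,\theta_i(x))\notin B$. Otherwise call it \emph{bad}. The mass of a closed strip is upper semicontinuous, so the closure of $B$ differs from $B$ only over grid lines. By (A2), the visits to $B$ have upper density at most $\Theta_x(B)$. By Markov's inequality, this is at most $\tau$ outside a subset of $Z$ of measure $\tau$.

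Remove that subset from $Z_1$, together with the null set of points that are atypical for the ergodic theorems used here or whose orbit meets a null atom of $\cA\vee\cD_j$. For $x\in Z_1$, the bad times now have upper density at most $3\tau$.

Let $G(n,K)$ be the set of $x\in Z_1$ that have at most $\sqrt\tau K$ bad times in $[n,n+K)$ and satisfy
$$\frac1K\sum_{i=n}^{n+K-1}(I-b)(f^ix)\le\int(I-b)\,d\mu+\tau .$$
If $4\tau(1+\lambda)\le\sqrt\tau$ and $2\tau\le\epsilon$, then (ii) follows from the ergodic theorem. For $x\in Z_1$, the $n$ for which the first condition fails have upper density at most $3\sqrt\tau$. The second condition fails with a probability that does not depend on $n$ and tends to zero with $K$. This gives (iii).

Put $b_i(x)=b(f^ix)$ if $i$ is good for $x$, and $b_i(x)=0$ otherwise. By \eqref{info} and the bound $\int b\,d\mu\ge(\beta-\tau^2)L$, for small $\tau$ every $x\in G(n,K)$ satisfies
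\begin{equation}\label{cost}
\sum_{i=n}^{n+K-1}\big(I(f^ix)-b_i(x)\big)\le(h-\beta\chi_1+\epsilon/3)\,pK .
\end{equation}

\emph{One step.} We turn to (i). Let $x,x'\in E$ and $i\le n+K$. Suppose that $i$ is good for both points, that they lie in the same atom of $\cP_0^i$, and that $y=f^ix$ and $y'=f^ix'$ lie in the same square $D\in\cD_j$. We claim that
\begin{equation}\label{onestep}
\cA(y')\cap D\subset\Sigma_{j,L}(y,\theta_i(x)).
\end{equation}
Let $v=d\pi_xA_i(x)$, whose kernel is $\theta_i(x)$. We have $\|A_{n+K}(x)\|\le C\|A_i(x)\|$. So for $K\ge K_0$, \eqref{transv} and the definition of $E$ give
$$|\pi(x)-\pi(x')|\le|J|\le2^{-j-L}\|v\| .$$
Since $x'=\varphi_{x,i}(y')$, property (a) gives $|v(y'-y)|\le(1+\sqrt2)2^{-j-L}\|v\|$. By (b), the atom $\cA(y')$ has diameter at most $3\cdot2^{-j-L}$. This proves \eqref{onestep}.

\emph{The tree.} Let $k=\lfloor K/p\rfloor$. Fix a residue $0\le r<p$ and put $i_q=n+r+qp$. For $0\le q\le k$, the \emph{nodes of depth $q$} are the atoms of
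$$\cP_0^{i_0}\vee f^{-i_0}\cD_j\vee\bigvee_{q'<q}f^{-i_{q'}}\cA$$
that meet $E$. As $E\subset P$, the number of nodes of depth 0 is bounded independently of $n$ and $K$. A node of depth $q$ lies in one atom of $\cP_0^{i_q}$ and is mapped by $f^{i_q}$ into one square $D\in\cD_j$. Its children correspond to distinct atoms $A\in\cA$.

Give such a child the weight $\mu(A\cap D)/\mu(D)$. This equals $2^{-I(f^{i_q}x)}$ for every $x$ in the child. Let $b^*$ be the largest value of $b_{i_q}$ on the points of $E$ in the child.

Fix $1\le t\le L$, and consider the children of a given node that have $b^*=t$. Each contains a point of $E$ for which $i_q$ is good and $b_{i_q}=t$. Fix one such point $x$. By \eqref{onestep}, all the corresponding sets $A\cap D$ lie in $\Sigma_{j,L}(f^{i_q}x,\theta_{i_q}(x))$. Since $(f^{i_q}x,\theta_{i_q}(x))\notin B$, their total weight is at most $2^{-t}$. The same bound is trivial for $t=0$. Hence, for every node,
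$$\sum_{\text{children}}2^{b^*}\cdot\text{weight}\le L+1 .$$
Multiply along the tree. Below a given node of depth 0, and for any real $\sigma$, there are at most $2^\sigma(L+1)^k$ nodes of depth $k$ that contain a point $x\in E$ with
\begin{equation}\label{residue}
\sum_{q<k}\big(I(f^{i_q}x)-b_{i_q}(x)\big)\le\sigma .
\end{equation}

As $r$ varies, the times $i_q$ with $q<k$ run through $[n,n+kp)$, which omits fewer than $p$ terms of \eqref{cost}. So for $K\ge K_0$, every $x\in E$ satisfies \eqref{residue} for some $r$, with $\sigma=(h-\beta\chi_1+\epsilon/2)K$. A node of depth $k$ meets boundedly many atoms of $\cP_0^{n+K}$, and $(L+1)^k\le2^{\tau K}$. Summing over $r$ and over the nodes of depth 0 proves (i) for large $K_0$.
\end{proof}

\subsection{Lower bounds for the dimension}
\begin{proposition}\label{lower}
If $(\pi,Z)$ is admissible, then $\dim_*\pi(\mu|_Z)\ge\beta$. If moreover $\mu(Z)=1$, then
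$$\dim_*\mu\ge\frac h{\chi_2}+\beta\Big(1-\frac{\chi_1}{\chi_2}\Big).$$
\end{proposition}

\begin{proof}
Apply Proposition \ref{count} with $\lambda=\chi_1/(\chi_2-\chi_1)$, or with $\lambda=0$ if $\chi_1=\chi_2$. By (ii) and the Shannon--McMillan--Breiman theorem, there are $N_0$ and $Z'\subset Z$ with $\mu(Z\setminus Z')\le2\epsilon$ and the following properties. First, $Z'\subset G(n,K)$ for $K\ge N_0$ and $n\le\lambda K$. Second, for $x\in Z'$ and $N\ge N_0$,
$$\mu(\cP_0^N(x))\le2^{-(h-\epsilon)N},\qquad\|A_N(x)\|\ge2^{-(\chi_1+\epsilon)N}.$$

Let $N$ be large and $|J|\le2^{-(\chi_1+2\epsilon)N}$. Part (i), with $n=0$ and $K=N$, gives
$$\mu(Z'\cap\pi^{-1}J)\le\#\cP\cdot2^{-(\beta\chi_1-2\epsilon)N}.$$
So $\dim_*\pi(\mu|_{Z'})\ge(\beta\chi_1-2\epsilon)/(\chi_1+2\epsilon)$. Letting $\epsilon\to0$ proves the first claim.

For the second, put $r_N=2^{-(\chi_1+3\epsilon)N}$, $n=\lfloor N\chi_1/\chi_2\rfloor$ and $K=N-n$. Then $r_N\le2^{-(\chi_2+\epsilon)n}$. By Lemma \ref{balls}, for a.e.\ $x$ and large $N$ the ball $B(x,r_N)$ meets at most $2^{\epsilon N}$ atoms of $\cP_0^n$. Its image under $\pi$ lies in an interval of length at most $2^{-(\chi_1+2\epsilon)N}$. If $\chi_1<\chi_2$, we apply (i) to each of these atoms. If $\chi_1=\chi_2$, then $K=0$ and no further count is needed. In both cases
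$$\mu(Z'\cap B(x,r_N))\le2^{\epsilon N}\,2^{(h-\beta\chi_1+\epsilon)K}\,2^{-(h-\epsilon)N}\le2^{-hn-\beta\chi_1K+3\epsilon N}.$$
This bounds the lower local dimension of $\mu|_{Z'}$, and we let $\epsilon\to0$.
\end{proof}

\subsection{Uniformity across scales}
\begin{proposition}\label{uniform}
If there is an admissible pair $(\pi,Z)$ with $\mu(Z)=1$, then $\dim\eta\ge\beta$ holds $\bQ$-almost surely.
\end{proposition}

\begin{proof}
Otherwise there is $\delta>0$ with $\bQ\{\dim\eta<\beta-\delta\}>\delta$. Let $\epsilon$ be small in terms of $\delta$ and $f$. Take $G(n,K)$ from Proposition \ref{count} and $R$ from Lemma \ref{regular}. Let $K$ be large and $M=\lceil(\chi_1+3\epsilon)K\rceil$.

Call a square $D'\in\cD_{j+M}$ \emph{heavy} if $\mu(D')>2^{-(\beta-\delta)M}\mu(D)$, where $D\in\cD_j$ is the square containing it. Each $D$ contains at most $2^{(\beta-\delta)M}$ heavy squares. By \eqref{cpdim} and weak convergence, for large $K$ and then large $N\in\mathcal N$,
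\begin{equation}\label{manyheavy}
\sum_{j<N}\mu\{x:\cD_{j+M}(x)\text{ is heavy}\}>\delta N .
\end{equation}

We pass from scales to times. Let $n(x,j)$ be the least $n$ with $\|A_n(x)\|\le2^{-j}$. There is an integer $C_0$, depending only on $f$, such that $n(x,j)<C_0(j+1)$ and $\|A_{n(x,j)}(x)\|\ge2^{-j}/C_0$, and such that $j\mapsto n(x,j)$ is at most $C_0$-to-one. Let $H_n$ be the set of $x$ such that $n=n(x,j)$ for some $j$ with $\cD_{j+M}(x)$ heavy. By \eqref{manyheavy},
\begin{equation}\label{manytimes}
\frac1{C_0N}\sum_{n<C_0N}\mu(H_n)>\frac\delta{C_0^2}.
\end{equation}

Let $E_n$ be the set of $x\in H_n\cap G(n,K)$ for which $n$ is $R$-regular and $\|A_K(f^nx)\|\ge2^{-(\chi_1+\epsilon)K}$. By (iii), Lemma \ref{regular} and the definition of $\chi_1$, for large $K$,
\begin{equation}\label{fewlost}
\limsup_{N}\frac1N\sum_{n<N}\mu(H_n\setminus E_n)\le4\epsilon .
\end{equation}
Since $\kappa_n(x)\le R$ on $E_n$, every $x\in E_n$ satisfies
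\begin{equation}\label{future}
\|A_{n+K}(x)\|\ge R^{-1}2^{-(\chi_1+\epsilon)K}\|A_n(x)\| .
\end{equation}

We claim that $\mu(E_n)\le\epsilon$ for all $n$. In what follows, ``bounded'' means bounded independently of $n$ and $K$. Fix $P\in\cP_0^n$. Split it into boundedly many pieces according to the position of $f^nx$ in a fine dyadic partition, so that Lemma \ref{distortion} applies on each square with $\omega=1/2$.

If a piece contains a point $x\in E_n$, then its diameter is at most $2\|A_n(x)\|$, and $\|A_n\|$ is within a factor 2 of $\|A_n(x)\|$ throughout the piece. So only boundedly many $j$ occur in the definition of $H_n$ on this piece. For each such $j$, the piece meets boundedly many squares of $\cD_j$. Therefore $E_n\cap P$ is covered by a bounded multiple of $2^{(\beta-\delta)M}$ sets, each contained in a heavy square of some $\cD_{j+M}$, with $2^{-j}\le C_0\|A_n\|$ on that set.

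The image of such a set under $\pi$ lies in an interval $J$ whose length is a bounded multiple of $2^{-j-M}$. By \eqref{future} and the choice of $M$, for large $K$ its points in $E_n$ satisfy $\|A_{n+K}(x)\|\ge2^{\epsilon K}|J|$. So (i) applies. The number of atoms of $\cP_0^{n+K}$ that meet $E_n\cap P$ is thus at most a bounded multiple of
$$2^{(\beta-\delta)M}\,2^{(h-\beta\chi_1+\epsilon)K}.$$
For small $\epsilon$ and large $K$, this number is at most $2^{(h-\delta\chi_1/2)K}$. The claim now follows from Lemma \ref{fano}.

Together with \eqref{fewlost}, the claim contradicts \eqref{manytimes} once $5\epsilon<\delta/C_0^2$.
\end{proof}

\subsection{Proof of Theorem \ref{technical}}
By Proposition \ref{uniform}, $\min\{1,\dim\eta\}\ge\beta$ almost surely. Its mean is $\beta$, so it equals $\beta$ almost surely. If $\beta<1$, then $\dim\eta=\beta$ almost surely, and \eqref{meandim} and Proposition \ref{lower} give
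$$\beta\ge\dim_*\mu\ge\frac h{\chi_2}+\beta\Big(1-\frac{\chi_1}{\chi_2}\Big).$$
This rearranges to $\beta\ge h/\chi_1$. In all cases, therefore,
$$\beta\ge\min\{1,h/\chi_1\}=\min\{1,\dly\mu\}.$$
Substituting in Proposition \ref{lower} yields $\dim_*\mu\ge\dly\mu$, and $\dim_*\pi(\mu|_Z)\ge\min\{1,\dly\mu\}$ for every admissible pair.

By Theorem \ref{upper}, the upper local dimension of $\mu$ is at most $\dly\mu$ almost everywhere. The same is then true of $\mu|_Z$ and of its Lipschitz image $\pi(\mu|_Z)$. The upper local dimension of a measure on $\RR$ is also at most 1 almost everywhere. So both measures are exact dimensional, with the stated dimensions. \qed

\section{Concluding remarks}
The restriction on the weak direction in Theorem \ref{main} is necessary. On the graphs of Corollary \ref{weier}, a Gibbs measure of entropy $0<h<\log n$ projects to the $y$-axis with dimension $h/\log n$. This is smaller than $\min\{1,h/\log a\}=\min\{1,\dim\mu\}$.

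Two planar cases are not covered by our results. The first is that of reducible measures with distinct exponents. There the strong direction is a function of the point, and Theorem \ref{wu} cannot exclude it. As $T_{m,n}$ shows, the answer then depends on arithmetic. The second is that of equal exponents for a map that is not conformal. In higher dimensions our argument would need an analogue of Theorem \ref{wu}.

We have also not shown that $\mu$ generates a CP-chain in the pointwise sense of \cite{HS,FFS,Al}. The proof shows only that $\min\{1,\dim\eta\}$ is almost surely constant under every limit of the averaged magnifications, and this is all that dimension preservation requires.

\end{document}
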